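# Integral Hecke operators at $p$ on the coherent cohomology of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fakhruddin and Pilloni conjectured that an explicitly normalized spherical Hecke algebra at $p$ acts on the coherent cohomology of $p$-integral toroidal compactifications. We prove this for Siegel varieties of every genus, at every prime and in every weight. For odd $p$ we also prove it for all Shimura varieties of Hodge type in regular weight, and for unitary varieties that are general linear at $p$ in every weight. The method adapts Stroh's treatment of bad reduction through 1-motives and the Kodaira–Spencer isomorphism.

## 1. Introduction

### 1.1. The conjecture

Put $k=\overline{\mathbb F}_p$, $O=W(k)$ and $L=O[1/p]$. Valuations satisfy $v(p)=1$.

Fix a Shimura datum of Hodge type with group $G$, and a neat level $K=K^pK_p$ with $K_p=G(\mathbb Z_p)$ hyperspecial. Assume $p>2$ unless the datum is the Siegel datum. Let $X/O$ be the integral canonical model, of relative dimension $d$, with its abelian scheme $A$ [Ki]. Let $X^\Sigma$ be a smooth projective toroidal compactification with boundary $D$ [FC, MP].

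Fix a maximal torus and a Borel subgroup $T\subset B\subset G_{\mathbb Z_p}$. Let $\rho$ be the half sum of the positive roots. A superscript $+$ denotes the dominant Weyl conjugate. The Hodge filtration on $H_1^{\rm dR}(A)$ gives a torsor under a parabolic $P\subset G_O$, chosen to contain the Borel opposite to $B$. Let $M\supset T$ be its Levi subgroup. The weights of $\mathfrak g/\mathfrak p$ form the set $\Phi_n$ of positive roots outside $M$.

Let $\kappa$ be an $M$-dominant weight, and let $V$ be any $M$-stable lattice in the irreducible representation of highest weight $\kappa$. It defines a vector bundle $\mathcal V$ on $X^\Sigma$, the canonical extension. Throughout, $\mathcal F$ denotes either $\mathcal V$ or $\mathcal V(-D)$. Refining $\Sigma$ does not change $R\Gamma(X^\Sigma,\mathcal F)$. Put
$$\infty=(-\kappa-\rho)^+ .$$
The weight $\kappa$ is *regular* if $\kappa+\rho$ is regular, or equivalently if $\infty-\rho$ is dominant.

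For $\gamma\in G(\mathbb A_f)$, let $X_\gamma/L$ be the Shimura variety of level $K\cap\gamma K\gamma^{-1}$. It has two finite étale maps $p_1,p_2$ to $X_L$, and a quasi-isogeny $\phi:p_2^*A\to p_1^*A$ with matrix $\gamma$ on Tate modules. The function $1_{K\gamma K}$ acts on rational cohomology by $\operatorname{tr}_{p_1}\circ\phi\circ p_2^*$.

For a dominant cocharacter $\lambda$ defined over $\mathbb Q_p$, put $T_\lambda=1_{K\lambda(p)K}$. Let $m_\lambda$ be the function whose Satake transform is the sum over the relative Weyl orbit of $\lambda$. The definition of the Satake transform gives
$$T_\lambda=\sum_{\mu\le\lambda}n_{\lambda\mu}\,p^{\langle\rho,\mu\rangle}m_\mu,\qquad n_{\lambda\mu}\in\mathbb Z,\quad n_{\lambda\lambda}=1.\tag{1}$$
Define
$$\mathcal H^{\rm int}_\kappa=\bigoplus_\lambda\mathbb Z\,p^{\langle\infty,\lambda\rangle}m_\lambda .$$
Fakhruddin and Pilloni use the characters $[V_\lambda]$ of the dual group instead of the $m_\lambda$. This gives the same ring, since the two bases are unitriangular over $\mathbb Z$ and $\infty$ is dominant.

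**Conjecture** ([FP, §4]). *The rational action of $\mathcal H^{\rm int}_\kappa$ extends to an action on $R\Gamma(X^\Sigma,\mathcal F)$.*

For elliptic modular forms of weight $w$, this is the familiar normalization of $T_p$ by $p^{-\min(1,w)}$.

### 1.2. Previous results

Fakhruddin and Pilloni [FP] proved the conjecture for Hilbert modular varieties, extending Emerton–Reduzzi–Xiao [ERX]. In higher rank they treated minuscule coweights, using local models. For $\mathrm{GSp}_{2g}$ this gives one of the $g$ noncentral generators. For unitary groups that are general linear at $p$ it gives all the generators, but they could not prove that the resulting operators commute.

A second operator in genus two was constructed by Pilloni [Pi]. Estimates for eigenvalues on rational cohomology are in [BP]. Lee–Madapusi and Görtz–He–Rapoport have announced work on integral Hecke correspondences in lectures, the latter including a result in the Siegel case. I know of no available manuscript for either project. They may overlap with parts of the theorem below, and nothing from them is used.

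### 1.3. The result

**Theorem.** *The conjecture holds in each of the following cases.*

* **(a)** *$G=\mathrm{GSp}_{2g}$, with $g$, $p$ and $\kappa$ arbitrary.*
* **(b)** *$G$ is any group of Hodge type, $p>2$, and $\kappa$ is regular.*
* **(c)** *The datum is of unitary PEL type, $p>2$, $G_{\mathbb Q_p}\simeq\mathbb G_m\times\prod_i\operatorname{Res}_{F_i/\mathbb Q_p}\mathrm{GL}_n$, and $\kappa$ is arbitrary.*

*More precisely, there is a ring homomorphism*
$$\mathbb Z[K^p\backslash G(\mathbb A_f^p)/K^p]\otimes\mathcal H^{\rm int}_\kappa\longrightarrow\operatorname{End}_{D(O)}R\Gamma(X^\Sigma,\mathcal F),$$
*compatible with refinement of $\Sigma$, which gives the usual action after inverting $p$.*

In particular the algebra acts on all the groups $H^i(X^\Sigma,\mathcal F/p^n)$. We make no claim about singular weights outside (a) and (c), or about data not of Hodge type.

### 1.4. The method

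Stroh [St] compactifies Siegel varieties with bad reduction without doing deformation theory on them. He observes that near the boundary a level structure at $p$ lives on a 1-motive, which is algebraic although the degenerating abelian variety is not. He takes all differential information from the Kodaira–Spencer isomorphism on the smooth model without level.

We apply both principles to arbitrary Hecke correspondences. The 1-motives bound the dimension of their supports (§2). This makes all relations between operators automatic and reduces integrality to codimension one (§3). There, the Kodaira–Spencer isomorphisms at the two smooth ends of a correspondence produce the conjectured exponent (§4). Singular weights also need cancellation between different double cosets, which we prove for Siegel varieties in §5.

## 2. The dimension of isogeny loci

Let $C$ be an algebraically closed field containing $k$ or $L$. For $C$-points $x,y,\dots$ of $O$-schemes of finite type, let $\operatorname{td}(x,y,\dots)$ be the transcendence degree, over $k$ or $L$, of the field they generate. We quote two results.

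**(A) The almost product structure.** Let $x\in X(C)$ in characteristic $p$, with $G$-isocrystal $b$. Put $\operatorname{def}(x)=\operatorname{rk}_{\mathbb Q_p}G-\operatorname{rk}_{\mathbb Q_p}J_b\ge0$. There is $x_0\in X(C)$ such that $A_{x_0}$ is isogenous to $A_x$, the group $A_{x_0}[p^\infty]$ descends to $k$, and
$$\operatorname{td}(x_0)\le c,\qquad \operatorname{td}(x_0,x)-\operatorname{td}(x_0)\le i,\qquad c+2i=d-\operatorname{def}(x).$$
Here $c$ is the dimension of a central leaf and $i$ is that of the reduced Rapoport–Zink space. This expresses the surjection from the product of an Igusa variety and a Rapoport–Zink space onto the Newton stratum. See [Oo] for Siegel varieties, [Ha] for Hodge type, and [Zh, Thm. 3.1] for the value of $i$.

**(B) Boundary charts** ([FC, Ch. IV], [St, §2], [MP, §4]). Each stratum of $X^\Sigma$ has the form $\Xi/E_\sigma$, with the following properties.

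* $\Xi$ has relative dimension $d$. It is a torsor under a split torus $E$ over an abelian scheme torsor over $X_h$. Here $X_h$ is the canonical model of a Shimura variety of Hodge type, possibly of dimension zero.
* $\Xi$ carries a polarized 1-motive $\mathbf M=[u:Y\to J]$, with constant lattice $Y$ and split toric part $\mathsf T$. Its abelian part comes from $X_h$. The map from $\Xi$ to the moduli stack of such rigidified 1-motives is quasi-finite.
* $X_*(E)$ embeds in $\operatorname{Hom}(Y,X_*(\mathsf T))$. For $\beta\in X_*(E)$, the point $\beta(t)$ acts by replacing $u$ with $u\cdot t^\beta$.
* $\sigma\subset X_*(E)_{\mathbb R}$ is a relatively open rational polyhedral cone. Through the polarization, its elements are positive definite forms on $Y_{\mathbb R}$. The subtorus $E_\sigma$ is generated by the cocharacters in $\sigma$.
* Let $R$ be a complete discrete valuation ring over $O$, with uniformizer $\varpi$, residue field $C$ and fraction field $F$. Take a point of $X(F)$ specializing to a point $x$ of the stratum. The 1-motive uniformizing $A_F$ is then $\mathbf M_{\beta(\varpi)z}$, where $\beta\in\sigma\cap X_*(E)$ and $z\in\Xi(R)$ reduces to a point above $x$.

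For the open stratum, $\Xi=X$ and $Y=0$.

**Lemma 2.1.** *Let $X,X'$ be canonical models of relative dimensions $d,d'$. Let $x,x'$ be $C$-points in characteristic $p$ with isogenous abelian varieties. Then*
$$2\operatorname{td}(x,x')\le d-\operatorname{def}(x)+d'-\operatorname{def}(x').$$

*Proof.* Choose $x_0,x_0'$ as in (A), and let $C_0$ be the algebraic closure of $k(x_0)$. Homomorphisms of $p$-divisible groups are unchanged under extension of algebraically closed fields. Hence the kernel of an isogeny $A_{x_0}\to A'_{x'_0}$ descends to $C_0$. So does $A'_{x_0'}$, with its polarization and level structure. As $X'$ is finite over a Siegel scheme, $x_0'\in X'(C_0)$.

By symmetry, $x_0$ and $x_0'$ are algebraic over each other. Therefore
$$\operatorname{td}(x,x')\le\min(c,c')+i+i'\le\tfrac12(c+2i+c'+2i').\qquad\square$$

**Lemma 2.2.** *Let $z\in\Xi(C)$ and $z'\in\Xi'(C)$ be points of two charts with isogenous 1-motives. Then $\operatorname{td}(z,z')\le d$.*

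*Proof.* Let $z_h,z_h'$ be their images in $X_h,X_h'$. Let $C_0\subset C$ be an algebraically closed subfield over which $z$ and $z'_h$ are defined. We claim that $z'$ is defined over $C_0$.

Let $N$ be the kernel of the isogeny $J\to J'$. The induced isogenies of toric and abelian parts descend to $C_0$. Hence so do $N\cap\mathsf T$ and the image $\bar N$ of $N$ in the abelian part. Given these, the possible $N$ form a torsor under the finite group scheme $\underline{\operatorname{Hom}}(\bar N,\mathsf T')$. So $N$ and $J'$ descend. Each element of $u'(Y')$ has a nonzero multiple in $J'(C_0)$, and therefore lies in $J'(C_0)$. The polarization descends by rigidity. Quasi-finiteness proves the claim.

In characteristic zero, $z_h'$ is algebraic over $z_h$, and the lemma follows. In characteristic $p$, we may assume by symmetry that the relative dimensions of $X_h,X_h'$ satisfy $d_h\ge d_h'$. The claim and Lemma 2.1 give
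$$\operatorname{td}(z,z')\le\operatorname{td}(z_h,z_h')+d-d_h\le d.\qquad\square$$

A *representative* of $x\in X^\Sigma(C)$ is a point of its chart $\Xi$ above $x$, over any algebraically closed extension of $C$. For $y\in X^{\Sigma'}(C)$, write $x\rightsquigarrow y$ if the 1-motive of **every** representative of $x$ is isogenous, after a field extension, to that of some representative of $y$.

Call a closed subset $W\subset X^\Sigma\times X^{\Sigma'}$ *admissible* if $x\rightsquigarrow y$ at all its geometric points. The relation is transitive, so composites of admissible sets are admissible. So are finite unions, and graphs of refinement maps.

**Proposition 2.3.**

1. *If $x\rightsquigarrow y$, then $\operatorname{td}(x,y)\le d$. Equality forces $x,y\in X$.*
2. *Given $\gamma$ and $\Sigma'$, the closure of the image of $X_\gamma$ in $X^\Sigma\times X^{\Sigma'}$ is admissible for all sufficiently fine $\Sigma$.*

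*Proof.* (1) The inequality follows from Lemma 2.2. Isogenies preserve toric rank, so $x$ is in the boundary exactly when $y$ is. In that case $\dim E_\sigma>0$, and we can choose a representative $z$ of $x$ transcendental over $C$. For a corresponding $z'$ we get $\operatorname{td}(x,y)+1\le\operatorname{td}(z,z')\le d$.

(2) Choose an integer $N$ such that $N\phi$ and $N\phi^{-1}$ are isogenies. For a lattice $Y$ of a chart, consider all cones $\iota_*\sigma'$, where $(Y',\sigma')$ comes from a chart of $\Sigma'$ and $\iota:Y'_{\mathbb Q}\simeq Y_{\mathbb Q}$ satisfies $NY\subset\iota Y'\subset N^{-1}Y$. These cones form finitely many $\mathrm{GL}(Y)$-orbits. By reduction theory [AMRT, Ch. II], each $\sigma$ meets only finitely many of them. There are finitely many strata, so after subdividing $\Sigma$ we have
$$\sigma\cap\iota_*\sigma'\ne\varnothing\ \Longrightarrow\ \sigma\subset\iota_*\sigma'.\tag{2}$$
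This persists under further refinement.

Let $(x,y)$ be a geometric point of the closure. After enlarging $C$ as much as we wish, it is the specialization of a point of $X_\gamma(F)$, with $R$ and $F$ as in (B). Uniformization is functorial [FC, Ch. III], so $N\phi$ gives an isogeny
$$\mathbf M_{\beta'(\varpi)z'}\longrightarrow\mathbf M_{\beta(\varpi)z}$$
whose semi-abelian part is defined over $R$.

The map $\beta$ is the composite $Y\to J(F)\to J(F)/J(R)=X_*(\mathsf T)$, and similarly for $\beta'$. The isogeny therefore intertwines $\beta'$ and $\beta$. Consequently it is also an isogeny $\mathbf M_{z'}\to\mathbf M_z$ over $R$. (This is Raynaud's decomposition of a 1-motive [Ra].) Reducing it, we find representatives $\bar z,\bar z'$ of $x,y$ with isogenous 1-motives.

The quasi-isogeny $\phi$ preserves polarizations up to a positive scalar. Hence $\beta\in\sigma\cap\iota_*\sigma'$, where $\iota$ is induced by $\phi$. By (2), every sufficiently divisible cocharacter $\beta_1\in\sigma$ is intertwined with a cocharacter $\beta_1'\in\sigma'$. So the isogeny persists when we act on $(\bar z,\bar z')$ by $(\beta_1(t),\beta_1'(t))$ with $t\in C^\times$. The points $\beta_1(t)$ generate $E_\sigma(C)$. This accounts for every representative of $x$. $\square$

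## 3. Reduction to codimension one

For an admissible $W\subset X^\Sigma\times X^{\Sigma'}$, put
$$\operatorname{Cor}_W=H^d_W\bigl(X^\Sigma\times X^{\Sigma'},\ \mathcal F\boxtimes(\mathcal F^\vee\otimes\omega)\bigr),$$
where $\omega$ is the relative canonical bundle. We use the standard calculus of kernels with supports, as in Chatzistamatiou–Rülling [CR].

Pullback, cup product and the trace along a smooth projection attach to each element of $\operatorname{Cor}_W$ a morphism
$$R\Gamma(X^{\Sigma'},\mathcal F)\to R\Gamma(X^\Sigma,\mathcal F)$$
in $D(O)$. The same operations on a triple product define a convolution $\operatorname{Cor}_W\otimes\operatorname{Cor}_{W'}\to\operatorname{Cor}_{W\circ W'}$. By base change and the projection formula, convolution induces composition of morphisms.

**Lemma 3.1.** *An element of $\operatorname{Cor}_W$ is determined by its restriction to $X_L\times X_L$.*

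*Proof.* The ambient scheme is regular of dimension $2d+1$. By Proposition 2.3(1), all points of $W$ have codimension at least $d$, and those of codimension $d$ lie in $X_L\times X_L$. The Cousin resolution embeds $\operatorname{Cor}_W$ in the sum of the local cohomology groups at these points. $\square$

For $f\in\mathbb Q[K\backslash G(\mathbb A_f)/K]$, let $c(f)$ be the kernel on $X_L\times X_L$ obtained by linearity from the finite étale correspondences $(X_\gamma,\phi)$. The convolution of $c(f)$ and $c(f')$ is $c(f*f')$.

Call $f$ *integral* if, for every $\Sigma'$ and all sufficiently fine $\Sigma$, the class $c(f)$ extends to $\operatorname{Cor}_W$ for some admissible $W$.

**Proposition 3.2.** *The integral functions form a ring. It acts on $R\Gamma(X^{\Sigma'},\mathcal F)$ in $D(O)$, compatibly with refinements and with the usual rational action.*

*Proof.* Admissibility is stable under unions and composites, so integral functions form a ring. By Lemma 3.1, extensions are unique. In particular, the convolution of the extensions of $c(f)$ and $c(f')$ is the extension of $c(f*f')$.

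If $\Sigma$ refines $\Sigma'$, the extension of $c(1)$ is the class of the graph. It induces the pullback isomorphism $\pi^*$. Let $f$ act by $(\pi^*)^{-1}\circ c(f)$. The convolution identity shows that this is independent of $\Sigma$, multiplicative, and compatible with refinement of $\Sigma'$.

The usual rational operator is defined using compactifications of the $X_\gamma$. Its kernel is supported on the closures of their images and extends $c(f)$. The proof of Lemma 3.1, applied over $L$, identifies it with ours. $\square$

Fix finitely many double cosets containing the support of $f$. Let $Z\subset X\times X$ be the reduced closure of the images of the corresponding $X_\gamma$, and let $\omega_Z$ be its dualizing sheaf. Then $c(f)$ is a section over $Z_L$ of
$$\mathcal N_Z=\omega_Z\otimes p_1^*\omega^{-1}\otimes\mathcal Hom(p_2^*\mathcal F,p_1^*\mathcal F).$$
Explicitly, $c(1_{K\gamma K})$ is the trace from $X_\gamma$ of $\det(dp_1)\otimes\phi$; compare [FP, §2].

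**Proposition 3.3.** *If $c(f)$ is a regular section of $\mathcal N_Z$ at the generic points of $Z_k$, then $f$ is integral.*

*Proof.* Take $\Sigma$ so fine that the closure $\bar Z\subset X^\Sigma\times X^{\Sigma'}$ is admissible. Since $\omega_{\bar Z}=\mathcal Ext^d(\mathcal O_{\bar Z},\omega\boxtimes\omega)$, a global section of $\mathcal N_{\bar Z}$ defines an element of $\operatorname{Cor}_{\bar Z}$. The sheaf $\omega_{\bar Z}$ satisfies Serre's condition $S_2$, so it suffices to check regularity in codimension one.

The generic points of $\bar Z_k$ have transcendence degree $d$. They lie in $Z$ by Proposition 2.3(1), so the hypothesis covers them.

At a codimension one point of characteristic zero, pass to the normalization in $X_\gamma$. It is smooth there, and $\phi$ extends to the canonical extensions by their functoriality. This settles $\mathcal F=\mathcal V$. For $\mathcal V(-D)$, note that $\det(dp_1)$ sends $p_1^*\omega(D)$ to forms with at most simple poles along the boundary. The reduced boundary is contained in $p_2^*D$, which gives the required regularity. $\square$

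By the trace map for dualizing sheaves, the hypothesis may be checked on any $O$-flat model of $\coprod X_\gamma$ that is finite over $Z$ near these generic points. In particular, prime-to-$p$ double cosets are integral: they extend to finite étale correspondences on $X$ with $\phi$ prime to $p$.

We shall use one more observation, which follows by induction on the dominance order.

**(G)** Suppose the $\lambda_i$ generate the monoid of dominant $\mathbb Q_p$-rational cocharacters, and $f_i\in m_{\lambda_i}+\sum_{\mu<\lambda_i}\mathbb Zm_\mu$. Then the elements $p^{\langle\infty,\lambda_i\rangle}f_i$ generate the ring $\mathcal H^{\rm int}_\kappa$.

## 4. The Kodaira–Spencer estimate

Let $\gamma=\lambda(p)$, and let $\tilde Z$ be the normalization of $X\times X$ in $X_\gamma$. Let $R$ be its strict henselization at a generic point of the special fibre. This is a discrete valuation ring, possibly highly ramified. Write $F$ for its fraction field.

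Trivialize the two $P$-torsors over $R$. Then $\phi$ becomes an element $h\in P(F)$, with image $\bar h\in M(F)$. By the Cartan decomposition, we can choose the trivializations so that $\bar h\in T(F)$ and its valuation
$$\nu\in X_*(T)_{\mathbb Q},\qquad\langle\chi,\nu\rangle=v(\chi(\bar h)),$$
is $M$-antidominant. Antidominance gives
$$\delta(\nu):=\sum_{\alpha\in\Phi_n}\max(0,\langle\alpha,\nu\rangle)=\sum_{\alpha>0}\max(0,\langle\alpha,\nu\rangle)=\langle\rho,\nu+\nu^+\rangle.\tag{3}$$

**Proposition 4.1.** *The section $\det(dp_1)\otimes\phi$ of $\mathcal N_{\tilde Z}$ has valuation at least $-\langle\infty-\rho,\nu^+\rangle$ at $R$.*

*Proof.* Let $\Omega_i\subset\Omega^1_{F/L}$ be the lattice $p_i^*\Omega^1_{X/O}$, for $i=1,2$. The Kodaira–Spencer isomorphism identifies $\Omega^1_{X/O}$ with the bundle attached to $(\mathfrak g/\mathfrak p)^\vee$. Since $\phi$ is horizontal, $\Omega_2=\bar h\,\Omega_1$. Thus $\Omega_1$ has a basis $(\eta_\alpha)_{\alpha\in\Phi_n}$ such that $\Omega_2$ has a basis $(a_\alpha\eta_\alpha)$ with $v(a_\alpha)=-\langle\alpha,\nu\rangle$.

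Both lattices lie in the image of $\Omega^1_{R/O}$. As $R$ is regular, it is a local complete intersection over $O$. Hence there is a natural map $\bigwedge^d\Omega^1_{R/O}\to\omega_{R/O}$ extending the identity over $F$. It follows that
$$\textstyle\bigwedge^d(\Omega_1+\Omega_2)\subset\omega_{R/O}.$$
So $\bigwedge_\alpha\eta_\alpha$ has valuation at least $\delta(\nu)$ in $\omega_{R/O}$. That is, $v(\det dp_1)\ge\delta(\nu)$.

The element $\bar h$ acts on $V$ with valuation at least $\langle\kappa,\nu\rangle$, because $\nu$ is $M$-antidominant. By (3), the total valuation is at least
$$\langle\kappa+\rho,\nu\rangle+\langle\rho,\nu^+\rangle\ \ge\ -\langle\infty,\nu^+\rangle+\langle\rho,\nu^+\rangle.\qquad\square$$

Next we bound the de Rham position $\nu$ by the étale position $\lambda$.

**Lemma 4.2.** *If $p>2$, then $\langle\chi,\nu^+\rangle\le\langle\chi,\lambda\rangle$ for every dominant weight $\chi$.*

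*Proof.* Put $a=\langle\chi,\lambda\rangle$. Let $U$ be a $G$-stable $O$-lattice in the irreducible representation of lowest weight $-\chi$. Then $p^a\lambda(p)$ preserves $U$. We claim that $p^a\phi$ is a regular map between the two de Rham bundles on $\tilde Z$ attached to $U$.

It suffices to check this on $O'$-points, for rings of integers $O'$ of finite extensions of $L$. Indeed, if a matrix coefficient had a pole along a component of $\tilde Z_k$, its inverse would be regular and zero at a general closed point of that component. By flatness that point lifts to some $O'$, and the coefficient would not be integral there.

Put $\mathfrak S=O[[s]]$. Kisin's theory attaches to an $O'$-point of $X$ a finite free $\mathfrak S$-module with tensors, namely the Frobenius pullback of the Breuil–Kisin module of $T_pA$. We use the following properties [Ki, 1.2.1, 1.3.4, 1.4.2], together with the Blasius–Wintenberger compatibility of Hodge tensors used there.

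* The tensors define a trivial $G$-torsor over $\mathfrak S$.
* Its base change to $O'$ is the de Rham torsor.
* Its base change to a discrete valuation ring $\mathcal E$ dominating $\mathfrak S_{(p)}$ is the torsor of $T_pA\otimes\mathcal E$.
* After inverting $p$, these identifications are functorial in quasi-isogenies.

Hence the de Rham matrix of $\phi$ is the specialization of an element
$$\tilde h\in G(\mathfrak S[1/p])\cap G(\mathcal E)\lambda(p)G(\mathcal E).$$
The entries of $p^a\tilde h$ on $U$ lie in $\mathfrak S[1/p]\cap\mathcal E=\mathfrak S$. This proves the claim.

So $p^ah$ preserves $U\otimes R$. For the Hodge grading of $U$, the matrix $h$ is block triangular with diagonal part $\bar h$. Thus $p^a\bar h$ also preserves $U\otimes R$. The weights conjugate to $-\chi$ give $a\ge\langle\chi,\nu^+\rangle$. $\square$

**Proof of (b).** Since $\infty-\rho$ is dominant, Proposition 4.1, Lemma 4.2 and Proposition 3.3 show that every $p^{\langle\infty-\rho,\lambda\rangle}T_\lambda$ is integral. Inverting (1) gives
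$$p^{\langle\infty,\lambda\rangle}m_\lambda\in\sum_{\mu\le\lambda}\mathbb Z\,p^{\langle\infty-\rho,\lambda\rangle}T_\mu\subset\sum_{\mu\le\lambda}\mathbb Z\,p^{\langle\infty-\rho,\mu\rangle}T_\mu .$$
Now apply Proposition 3.2. $\square$

**Proof of (c).** The monoid in (G) is generated by central and minuscule cocharacters. For these, $m_\lambda=p^{-\langle\rho,\lambda\rangle}T_\lambda$ and $X_\gamma$ has parahoric level.

The moduli scheme of isogenies extending $X_\gamma$ is proper over $X\times X$. By Görtz [Gö], it is flat with reduced special fibre, hence normal. It therefore maps properly and birationally to $\tilde Z$, and this map is an isomorphism over codimension one points. So $p$ is a uniformizer of $R$, and $\nu\in X_*(T)$.

For a product of general linear groups, an integral dominant cocharacter bounded by a minuscule one equals it. Lemma 4.2 gives $\nu^+=\lambda$. Propositions 4.1, 3.3 and 3.2, with (G), finish the proof. $\square$

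## 5. Siegel varieties in all weights

Let $G=\mathrm{GSp}_{2g}$, with $p$ arbitrary. Then $d=g(g+1)/2$ and $M=\mathrm{GL}_g\times\mathbb G_m$, where the first factor corresponds to $\operatorname{Lie}A$. Identify cocharacters of $\mathrm{Sp}_{2g}$ with $\mathbb Z^g$. On these, $\rho=(g,\dots,1)$, and $\kappa+\rho$ is a sequence of **distinct integers** $\xi_1>\dots>\xi_g$.

The dominant cocharacters are generated by the central ones, the minuscule cocharacter $\mu_0$ of similitude $1$, and
$$\lambda_j=(1^j,0^{g-j}),\qquad 1\le j\le g .$$
Put $\lambda_0=0$. The number $\langle\infty,\lambda_j\rangle$ is the sum of the $j$ largest among the $|\xi_a|$.

By Lemma 2.1, every generic point of $Z_k$ has defect zero. For $\mathrm{GSp}_{2g}$ this means that it is ordinary. (Compare the density of the ordinary locus in [FC, Ch. VII] and [We].)

If $\lambda$ is central, then $\nu=\lambda$. If $\lambda=\mu_0$, then $\phi$ and $p\phi^{-1}$ are isogenies. The formal groups are of multiplicative type, so $\operatorname{Lie}\phi$ has elementary divisors in $\{1,p\}$, and $\nu^+=\mu_0$. Proposition 4.1 therefore handles these generators.

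Define $F(t)=\sum_jF_jt^j$ to be the polynomial over the Hecke algebra with Satake transform
$$\prod_{a=1}^g(1+tx_a)(1+tx_a^{-1}).$$
For $j\le g$ we have $F_j\in m_{\lambda_j}+\sum_{i<j}\mathbb Zm_{\lambda_i}$. By (G), part (a) reduces to the following statement.

**Proposition 5.1.** *For $1\le j\le g$, the function $p^{\langle\infty,\lambda_j\rangle}F_j$ is integral.*

### 5.1. A character sum

Put $\epsilon=1/p$, and write $\binom nl_p$ and $\binom nl_\epsilon=\epsilon^{l(n-l)}\binom nl_p$ for Gaussian binomial coefficients. Let $\mathbb E_n$ denote the average over symmetric $n\times n$ matrices $u$ over $\mathbb F_p$.

The polynomial in the next lemma is a variant of one in Andrianov's factorization of Hecke polynomials [An]. The use of isotropic subspaces follows Hafner–Walling [HW].

**Lemma 5.2.** *For each additive character $\psi$ of the symmetric $n\times n$ matrices, there is a polynomial*
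$$B(z)=\sum_eb_ez^e=\prod_{a=1}^{r}\bigl(1\pm\epsilon^{\lfloor a/2\rfloor}z\bigr),\qquad r\le n,$$
*such that every function $w$ of the corank of $u$ satisfies*
$$\mathbb E_n[\psi w]=\sum_eb_e\,\mathbb E_{n-e}[w].$$

*Proof.* Fix a primitive $p$-th root of unity $\zeta$ and write $\psi(u)=\zeta^{\sum_{i\le j}a_{ij}u_{ij}}$. Put $Q=\sum_{i\le j}a_{ij}y_iy_j$. Let $\alpha_j$ count the $j$-dimensional subspaces on which $Q$ vanishes.

It suffices to treat $w(c)=\binom cl_p$, which counts the $l$-dimensional subspaces of $\ker u$. The matrices killing a given such subspace form a vector space of dimension $(n-l)(n-l+1)/2$. The character $\psi$ is trivial on this space exactly when $Q$ vanishes on the annihilator of the subspace. Hence
$$\mathbb E_n[\psi w]=\epsilon^{l(l+1)/2}A_l,\qquad A_l:=\epsilon^{l(n-l)}\alpha_{n-l}.$$
For $Q=0$ we have $A_l=\binom nl_\epsilon$. So we must prove
$$A_l=\sum_eb_e\binom{n-e}{l}_\epsilon .$$

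For every $p$, the form $Q$ is an orthogonal sum of zero lines, hyperbolic planes, and an anisotropic form of dimension at most $2$. For an anisotropic form, $A_n=1$ and the other $A_l$ vanish. In dimensions $0,1,2$ we take respectively
$$B=1,\qquad B=1-z,\qquad B=(1-z)(1-\epsilon z).$$

Now use induction, with a superscript $0$ for the smaller form. Adding a zero line gives $\alpha_j=p^j\alpha^0_j+\alpha^0_{j-1}$, so $A_l=A^0_{l-1}+\epsilon^lA^0_l$. This is Pascal's rule for $\binom nl_\epsilon$, and $B$ is unchanged.

Adding a hyperbolic plane, to reach dimension $n$, gives
$$\alpha_j=\alpha^0_{j-1}+p^j\alpha_j^0+p^{n-1-j}\alpha^0_{j-1}.$$
To see this, fix a nonzero singular vector $y$ of the plane. The first term counts subspaces containing $y$, and the second counts the other subspaces of $y^\perp$. For the third, there are $p^{n-2}$ singular vectors pairing to $1$ with $y$. Each lies in $\alpha^0_{j-1}$ of the subspaces being counted, and each subspace not in $y^\perp$ contains $p^{j-1}$ of them. Thus
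$$A_l=\epsilon^{n-l}\bigl(A^0_{l-2}+(1+\epsilon^{l-1})A^0_{l-1}\bigr).$$
The two Pascal rules give
$$\binom{m+2}l_\epsilon+(\epsilon-1)\binom{m+1}l_\epsilon-\epsilon\binom ml_\epsilon=\epsilon^{m+2-l}\left[\binom m{l-2}_\epsilon+(1+\epsilon^{l-1})\binom m{l-1}_\epsilon\right].$$
Taking $m=n-2-e$ shows that $B(z)=(1-z)(1+\epsilon z)B^0(\epsilon z)$ works. It has the required form. $\square$

### 5.2. The kernel in Serre–Tate coordinates

Let $\mathcal I$ parametrize two points $A,A'$ of $X$ and a quasi-isogeny $\phi:A'\to A$ preserving polarizations and level structures, with $p\phi$ an isogeny. This scheme is finite over $X\times X$. Its generic fibre is $\coprod_{j=0}^gX_{\lambda_j(p)}$, and these double cosets contain the support of $F(t)$. Let $w(c)\in\mathbb Q[t]$ be the value of $F(t)$ at $\lambda_{g-c}(p)$.

Fix an ordinary $k$-point of $\mathcal I$. Use $\phi$ to regard the étale Tate modules $H=T_pA(k)$ and $H'=T_pA'(k)$ as lattices in one space. Choose bases $e_i$ of $H$ and $e'_i=p^{-\nu_i}e_i$ of $H'$, with
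$$\nu=((-1)^{r'},0^n,1^r).$$

By Serre–Tate theory [Ka, Thm. 2.1], deformations of $A$ and $A'$ are given by symmetric pairings $q,q'$ with values in $\widehat{\mathbb G}_m$. The isogeny $p\phi$ lifts exactly when $q(pe_i',e_j)=q'(e_i',pe_j)$ for all $i,j$. Put $q_{ij}=q(e_i,e_j)$ and $q'_{ij}=q'(e_i',e_j')$. Removing redundant equations leaves one for each $i\le j$:
$$\begin{cases}(q'_{ij})^{p^{\nu_i+\nu_j}}=q_{ij}&\text{if }\nu_i+\nu_j>0,\\ (q'_{ij}/q_{ij})^p=1&\text{if }\nu_i=\nu_j=0,\\ q'_{ij}=q_{ij}^{\,p^{-\nu_i-\nu_j}}&\text{otherwise.}\end{cases}\tag{4}$$
So $p_1$ is finite flat on completed local rings. The Lie algebras are canonically trivialized by $H^\vee$ and $H'^\vee$. In the resulting trivializations, $\phi$ acts on $V$ by the constant matrix $\nu(p)$, whose valuation is at least $\langle\kappa,\nu\rangle$.

At a geometric point of the generic fibre of (4), write $q'_{ij}/q_{ij}=\zeta^{u_{ij}}$ in the middle block $\nu_i=\nu_j=0$. This defines a symmetric $n\times n$ matrix $u$ over $\mathbb F_p$. We claim that the point has type $\lambda_{g-c}$, where $c$ is the corank of $u$.

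Indeed, compatible $p$-power roots of the $q_{ij}$ split the extension
$$0\to H^\vee(1)\to T_pA\to H\to0,$$
and likewise for $A'$. By (4), we can choose the roots for $q$ and $q'$ to match outside the middle block. In the middle block, the two splittings differ by $\tilde u/p$ for a symmetric lift $\tilde u$ of $\pm u$. Thus
$$\phi(T_pA')=\begin{pmatrix}1&\tilde u/p\\0&1\end{pmatrix}\nu(p)\,T_pA .$$
The quotient of this lattice by its intersection with $T_pA$ has dimension $r+r'+\operatorname{rk}u=g-c$. This proves the claim.

By duality for the finite flat map $p_1$, the kernel of $F(t)$ is the functional $a\mapsto\operatorname{tr}_{p_1}(wa)$ tensored with $\nu(p)$. By (4), a basis of the completed local ring over that of $X$ consists of the elements
$$\psi(u)\prod_{\substack{i\le j\\ \nu_i+\nu_j>0}}(q'_{ij})^{a_{ij}},\qquad0\le a_{ij}<p^{\nu_i+\nu_j}.$$
The functional vanishes unless all $a_{ij}=0$. In that case its value is
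$$I_\nu(\psi)=p^{\delta(\nu)+n(n+1)/2}\,\mathbb E_n[\psi w]=p^{\langle\rho,\nu\rangle+d}\,\mathbb E_n[\psi w].\tag{5}$$
Here we used (3) and $\langle\rho,\nu^+\rangle=d-n(n+1)/2$. By Proposition 3.3, it remains to prove
$$\langle\kappa,\nu\rangle+v\bigl([t^j]I_\nu(\psi)\bigr)\ge-\langle\infty,\lambda_j\rangle,\tag{6}$$
where $[t^j]$ denotes the coefficient of $t^j$.

### 5.3. Proof of Proposition 5.1

First take $\psi=1$. Given $A$, the reduction of $(A',\phi)$ is determined by $H'$. So $I_\nu(1)$ is the sum of $F(t)$ over all self-dual lattices in $T_pA\otimes\mathbb Q$ with image $H'$ in $H\otimes\mathbb Q$. Equivalently,
$$I_\nu(1)=p^{\langle\rho-\rho_M,\nu\rangle}F_M(\nu(p)),$$
where $F_M$ is the normalized constant term along the Siegel parabolic, and $\rho_M$ is the half sum of the positive roots of $M$.

The function $F_M$ has the same Satake transform as $F(t)$. On $\mathrm{GL}_g$, the $a$-th elementary symmetric function of the $x_i^{\pm1}$ corresponds to $p^{-a(g-a)/2}$ times the minuscule double coset of type $\pm(1^a,0^{g-a})$.

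Consider the convolution of the cosets of types $(1^a,0^{g-a})$ and $-(1^{a'},0^{g-a'})$. Its value at $\nu(p)$ counts the lattices of the appropriate index between $p(\Lambda+\nu(p)\Lambda)$ and $\Lambda\cap\nu(p)\Lambda$, where $\Lambda=\mathbb Z_p^g$. The quotient of these two lattices is $\mathbb F_p^n$. So the value is $\binom nl_p$ if $(a,a')=(r+l,r'+l)$, and it is zero if there is no such $l$. For these $a,a'$,
$$\tfrac12a(g-a)+\tfrac12a'(g-a')=-\langle\rho_M,\nu\rangle+l(n-l).$$
It follows that
$$I_\nu(1)=p^{\langle\rho,\nu\rangle}t^{g-n}\sum_l\binom nl_\epsilon t^{2l}.$$

Comparing with (5) determines $\mathbb E_n[w]$ for every $0\le n\le g$. Lemma 5.2 then gives, for every $\psi$,
$$I_\nu(\psi)=p^{\langle\rho,\nu\rangle}\,t^{g-n}\sum_{e,l}b_e\binom{n-e}l_\epsilon t^{e+2l}.\tag{7}$$

Put $i=j-(g-n)$, so that $i\le n$. If $i<0$, the coefficient of $t^j$ vanishes. Otherwise, for $e+2l=i$,
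$$v(b_e)\ge-\sum_{a=n-e+1}^n\lfloor a/2\rfloor,\qquad v\left(\binom{n-e}l_\epsilon\right)=-l(n-e-l)=-\sum_{a=n-i+1}^{n-e}\lfloor a/2\rfloor .$$
By (7), the left side of (6) is therefore at least
$$\langle\kappa+\rho,\nu\rangle-\sum_{a=n-i+1}^n\lfloor a/2\rfloor\ \ge\ -\sum_{\nu_a\ne0}|\xi_a|-\sum_{a=n-i+1}^n\lfloor a/2\rfloor.\tag{8}$$

The $n$ integers $\xi_b$ with $\nu_b=0$ are distinct. Among distinct integers, the $a$-th smallest absolute value is at least $\lfloor a/2\rfloor$. So the last sum in (8) is at most the sum of the $i$ largest of these $n$ absolute values.

Thus (8) is at least minus a sum of $|\xi_b|$ over $(g-n)+i=j$ distinct indices. This is at least $-\langle\infty,\lambda_j\rangle$, which proves (6). Proposition 5.1 follows, and with Proposition 3.2 so does part (a) of the theorem. $\square$
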